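\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\val}{\operatorname{val}}

\title{Highly connected Hamiltonian graphs with a triangle\\ are almost pancyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Bondy's meta-conjecture (1973) predicts that conditions which force a Hamilton cycle also force cycles of all other lengths. We prove a general asymptotic form of this: for every $\eps>0$ there is a constant $k$ such that every $k$-connected $n$-vertex graph with a Hamilton path and a triangle has cycles of all lengths between $\eps n$ and $(1-\eps)n$. Nothing is assumed about the independence number.

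This follows from two results. First, the circumference of a $k$-connected graph is asymptotically equal to the order of a longest path as $k\to\infty$, which confirms a conjecture of Bondy and Locke (1981). Second, an $n$-vertex graph of large constant minimum degree that has an $m$-cycle has cycles of all lengths of the same parity between $\eps n$ and $m-\eps n$.
\end{abstract}

\section{Introduction}

An $n$-vertex graph is \emph{Hamiltonian} if it has a cycle of length $n$, and \emph{pancyclic} if it has cycles of all lengths from $3$ to $n$. Bondy \cite{Bondy71} showed in 1971 that Dirac's condition for Hamiltonicity gives pancyclicity, except for balanced complete bipartite graphs. His `meta-conjecture' \cite{Bondy73} predicts the same behaviour for almost every non-trivial sufficient condition for Hamiltonicity.

An important test case is the condition $\kappa(G)\ge\alpha(G)$ of Chv\'atal and Erd\H{o}s \cite{CE}, where $\kappa$ denotes connectivity and $\alpha$ independence number. Jackson and Ordaz \cite{JO} conjectured that $\kappa(G)>\alpha(G)$ forces pancyclicity. Keevash and Sudakov \cite{KS} proved this up to a constant factor, Dragani\'c, Munh\'a Correia and Sudakov \cite{DMS} proved it asymptotically, and Letzter \cite{Letzter} proved it for all large graphs. Liu, Yang and Zeng \cite{LYZ1} then showed that, for large graphs, $\kappa(G)\ge\alpha(G)$ and a triangle suffice. They also proved \cite{LYZ2} that a Hamiltonian graph has cycles of all lengths from $10^{114}\alpha(G)$ to $n$. Finally, the recent proof of Chv\'atal's toughness conjecture \cite{Tough} shows that $(10^{64}/\eps)$-tough graphs have cycles of all lengths from $\max\{3,\eps n\}$ to $n$.

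Each of these results relies on a hypothesis that bounds the independence number. We show that, to obtain almost all cycle lengths, it does not matter why the graph is Hamiltonian. Constant connectivity and a triangle are enough, and even a Hamilton path will do.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and $g\ge3$ there is $k$ such that the following holds for every $k$-connected $n$-vertex graph $G$ with a Hamilton path.
\begin{enumerate}[label=\rm(\roman*)]
\item If $G$ has an odd cycle of length at most $g$, then it has cycles of all lengths in $[\eps n,(1-\eps)n]$.
\item In any case, $G$ has cycles of all even lengths, or of all odd lengths, in $[\eps n,(1-\eps)n]$.
\end{enumerate}
\end{theorem}

For fixed $k$, neither error term can be replaced by $o(n)$; see Section~\ref{sec:conc}. The theorem has two ingredients, each of which addresses an older problem.

The first compares paths and cycles. Bondy and Locke \cite{BL} proved that a $3$-connected graph with a path of length $L$ has a cycle of length at least $2L/5$. A conjecture going back to their work states that for $k$-connected graphs the constant can be taken to tend to $1$ as $k\to\infty$. The best general bound that we know of is Locke's \cite{Locke} constant $(2k-4)/(3k-4)$, which tends to $2/3$. We prove the conjecture in a stronger form, with prescribed ends.

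\begin{theorem}\label{thm:long}
For every $\eps>0$ there is $k$ such that, if a $k$-connected graph has a path on $N$ vertices, then any two of its vertices are joined by a path on at least $(1-\eps)N$ vertices. In particular, it has a cycle of length at least $(1-\eps)N$.
\end{theorem}

The second ingredient needs only a minimum degree condition.

\begin{theorem}\label{thm:exact}
For every $\eps>0$ there is $d$ such that the following holds. If an $n$-vertex graph with minimum degree at least $d$ has a cycle of length $m$, then it has a cycle of every length $\ell\equiv m\pmod 2$ with $\eps n\le\ell\le m-\eps n$.
\end{theorem}

The closest earlier result is due to Gould, Haxell and Scott \cite{GHS}, who obtained such intervals, with constant error terms, when the minimum degree is linear in $n$. For bounded degrees the focus has been on the number of cycle lengths. Extending a conjecture of Jacobson and Lehel, Verstra\"ete \cite{Ver} conjectured that Hamiltonian graphs with minimum degree at least $3$ have $\Omega(n)$ cycle lengths. Buci\'c, Gishboliner and Sudakov \cite{BGS} found $n^{1-o(1)}$ lengths; see \cite{Three} for very recent work on this conjecture. Theorem~\ref{thm:exact} gives $(1/2-o(1))n$ lengths as soon as the minimum degree tends to infinity, however slowly. Bipartite graphs show that $1/2$ is optimal.

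\paragraph{Rotations that create cycles.}
P\'osa's rotations \cite{Posa} move the end of a path while keeping it a path. To prove Theorem~\ref{thm:long} we also allow moves that split off a cycle. The end can then be taken to any vertex cheaply, but the number of cycles produced is unbounded. Two long cycles in a highly connected graph can be joined at a small proportional loss (for another use of cycle joining, see Ma and Zhao \cite{MZ}), so the difficulty is that these losses accumulate. We choose the moves by a search that arranges the graph in layers, each crossed by the cycles a bounded number of times. The cycles can then be joined so that each layer pays for boundedly many joins.

For Theorem~\ref{thm:exact} we follow \cite{DMS,Letzter} in combining coarse shortening with a flexible part of the cycle, and \cite{BGS} in adding up length changes from disjoint pairs of subpaths. Since no short chords need exist, we obtain the flexible part from sumset estimates.

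\paragraph{Organisation of the paper.}
Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from the other two theorems, and Section~\ref{sec:prelim} collects notation and tools. Theorems~\ref{thm:long} and~\ref{thm:exact} are proved in Sections~\ref{sec:long} and~\ref{sec:exact}, apart from a counting lemma, proved in Section~\ref{sec:count}. Section~\ref{sec:conc} contains examples and an open question.

\section{Proof of the main theorem}\label{sec:main}

We write $a\ll b$ when $a$ is chosen small enough in terms of $b$ and the constants chosen before it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1/k\ll\delta\ll\eps,1/g$. By Theorem~\ref{thm:exact}, applied with $\eps/2$, a cycle of length at least $(1-\eps/2)n$ yields all lengths of its parity in $[\eps n,(1-\eps)n]$. Theorem~\ref{thm:long} provides such a cycle, proving (ii).

For (i) we need such cycles of both parities. Write $p(H)$ for the order of a longest path in $H$. If $H$ is $(k-g)$-connected, then $p(H)>k-g$ and $H$ has a cycle of length at least $(1-\delta)p(H)$. Hence $p(H-v)\ge(1-2\delta)p(H)$ for every vertex $v$. Let $xz$ be an edge of an odd cycle $O$ of length at most $g$, and delete the other vertices of $O$ one at a time. By Theorem~\ref{thm:long}, the remaining graph has an $xz$-path on at least $(1-2g\delta)n$ vertices. Closing it with each of the two $xz$-paths of $O$ gives the required cycles.
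\end{proof}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Paths.}
We write $|P|$ for the number of vertices of $P$. Paths and cycles are given a direction, and $v^-$ and $v^+$ are the predecessor and successor of $v$. On a path, $u<v$ means that $u$ comes before $v$.

\paragraph{Splices and exchanges.}
Let $H$ be a path or a cycle, and $H'$ a cycle disjoint from it. Let $Q,Q'$ be disjoint paths from $H$ to $H'$ whose interiors avoid both. From each of $H$ and $H'$, delete the edges and interior vertices of a subpath between the ends of $Q$ and $Q'$, and then add $Q$ and $Q'$. This gives a path with the same ends as $H$, or a cycle. We call the operation a \emph{splice}, with \emph{connectors} $Q$ and $Q'$.

Suppose that $u,u',v,v'$ appear in this order on a path or cycle, and that $uv$ and $u'v'$ are edges. The \emph{exchange} along these edges goes from $u$ to $v$, backwards to $u'$, and then to $v'$. It omits exactly the vertices strictly between $u$ and $u'$ and those strictly between $v$ and $v'$.

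\subsection{Sumsets and patterns}
All sets of integers below are finite and non-empty. We often use the bound $|X+Y|-1\ge(|X|-1)+(|Y|-1)$. We also need three known results.

\begin{theorem}[Ruzsa's triangle inequalities, see \cite{Ruzsa}]\label{thm:ruzsa}
For sets of integers $U,X,Y$, both $|U||X-Y|$ and $|U||X+Y|$ are at most $|U+X||U+Y|$.
\end{theorem}

\begin{theorem}[Lev \cite{Lev}]\label{thm:lev}
Let $g,L\ge1$ and $h\ge3$ be integers with $g\ge2\lceil(L-1)/(h-2)\rceil$. Let $X_1,\dots,X_g\subseteq[0,L]$ be sets of at least $h$ integers, none contained in an arithmetic progression with difference greater than $1$. Then $X_1+\dots+X_g$ contains $g(h-1)$ consecutive integers.
\end{theorem}

\begin{theorem}[Marcus--Tardos \cite{MT}, for the pattern $3412$]\label{thm:MT}
There is a constant $c$ such that any $cn$ points of $[n]^2$ include points $(u_i,v_i)$, $i\in[4]$, with $u_1<u_2<u_3<u_4$ and $v_3<v_4<v_1<v_2$.
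\end{theorem}

\section{Long paths}\label{sec:long}

Here we prove Theorem~\ref{thm:long}. We first trade a given path for a path with the right ends together with some cycles, and then join these together.

\subsection{Lemmas}
A \emph{packing} $\cF$ in $G$ is a collection of vertex-disjoint \emph{pieces}. At most one piece is a path (possibly a single vertex), and the others are cycles. Consider a partition of $V(G)$ into \emph{layers} $V_1,\dots,V_r$. We set $V_i=\emptyset$ for $i\notin[r]$, and write $V_{\le i}$, $V_{>i}$, and so on, for unions of layers. The partition is a \emph{$w$-layering} for $\cF$ if the following hold for every $i$.
\begin{enumerate}[label=\rm(L\arabic*)]
\item\label{L1} At most $w$ pieces meet $V_i$, and at most $w$ edges of pieces join $V_{\le i}$ to $V_{>i}$.
\item\label{L2} There is a set $X_i$ of at most $w$ vertices such that every path in $G$ from $V_{<i}$ to $V_{>i}$ meets $X_i\cup(V_i\cap V(\cF))$.
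\end{enumerate}

\begin{lemma}\label{lem:sweep}
Let $q\ge1$, let $G$ be $k$-connected with $k\ge4q$, let $P$ be a path on $N$ vertices starting at $x$, and let $z\in V(G)$. There is a packing that includes an $xz$-path, covers at least $N-N/q-2$ vertices, and has a $14q$-layering with at most $2N/k+4$ layers.
\end{lemma}

\begin{lemma}\label{lem:join}
For every $w\ge1$ and $0<\delta\le1/4$ there is $K=K(w,\delta)$ such that the following holds. Let $\cF$ be a non-empty packing in a $K$-connected graph. Suppose that $\cF$ has a $w$-layering and that every piece has at least $K$ vertices. Then the pieces can be spliced into one piece with at least $(1-\delta)|V(\cF)|$ vertices.
\end{lemma}

\subsection{Proof of the long path theorem}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Assume $\eps<1$. Put $q=\lceil20/\eps\rceil$, $\delta=1/q$ and $w=14q$. Choose integers $1=K_0<K_1<\dots<K_{wq}$ with $K_{j+1}\ge K(4w+wK_j,\delta)$. Let $k$ be large in terms of all these constants, and let $G$ be $k$-connected.

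\begin{claim}\label{cl:move}
If $P$ is a path on $N\ge k/2$ vertices starting at $x$, and $z$ is not among its first $q$ vertices, then there is an $xz$-path on at least $(1-6\delta)N$ vertices.
\end{claim}

\begin{proof}
Let $x'$ be the $q$th vertex of $P$, and obtain $G'$ by deleting the first $q-1$ vertices. Lemma~\ref{lem:sweep} gives a packing $\cF$ in $G'$ that includes an $x'z$-path $Q$, covers at least $(1-2\delta)N$ vertices, and has a $w$-layering with $r\le12N/k$ layers.

We need to remove the small pieces. Call a layer \emph{$j$-bad} if it meets a piece with order in $[K_j,K_{j+1})$. Each layer is $j$-bad for at most $w$ values of $j$. So we can fix $j<wq$ such that the $j$-bad layers contain at most $\delta|V(\cF)|$ vertices of $\cF$. Call the other layers \emph{good}. Let $\cF'$ consist of the pieces with at least $K_{j+1}$ vertices that meet a good layer or equal $Q$. Any other piece that meets a good layer has fewer than $K_j$ vertices, so
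\[|V(\cF')|\ge(1-\delta)|V(\cF)|-rwK_j\ge(1-4\delta)N.\]

Merge consecutive layers into groups, each containing exactly one good layer. This is a $(4w+wK_j)$-layering for $\cF'$. Indeed, a piece of $\cF'$ that meets a group either meets its good layer $V_i$, or has an edge leaving the group, or is $Q$. For \ref{L2}, add to $X_i$ the vertices of the discarded pieces that meet $V_i$.

If $Q\in\cF'$, then Lemma~\ref{lem:join} gives an $x'z$-path in $G'$ on at least $(1-5\delta)N$ vertices, which we extend to $x$. Otherwise $|Q|<K_{j+1}$, and the lemma, applied in $G'-V(Q)$, gives a cycle $C$ of length at least $(1-5\delta)N$. Extend $Q$ to $x$ along $P$. It now has at least $q$ vertices, so by Menger's theorem it is joined to $C$ by $q$ disjoint paths. Two of them end at distance at most $|C|/q$ along $C$, and we splice along these.
\end{proof}

Now let $P$ be a longest path, so that $|P|>k$, and let $x\ne z$. We first obtain a path starting at $x$: if $x$ is among the first $q$ vertices of $P$ we delete the earlier ones, and otherwise we apply the claim. If $z$ is not among the first $q$ vertices of the new path, we apply the claim again. If it is, we delete the vertices before $z$ and apply the claim with the roles of $x$ and $z$ exchanged. In total we lose at most $12\delta|P|\le\eps|P|$ vertices. Taking $x$ and $z$ adjacent gives the cycle.
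\end{proof}

\subsection{Moving the end of a path}

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
Let $y$ be the last vertex of $P$. A \emph{link} is a path joining two vertices of $P$ with no interior vertex on $P$. We grow a set $R\subseteq V(P)$, starting with $\{y\}$. A \emph{gap} is a component of $P-R$. Let $B(R)$ be the set of ends of gaps, and call the interior vertices of gaps \emph{fresh}. Until $R=V(P)$, we perform one of two steps.
\begin{itemize}
\item \emph{Jump.} Suppose that there are fewer than $q$ gaps and some vertex of $R$ has a link to a fresh vertex. Let $u$ be the earliest added such vertex, and fix a link from $u$ to a fresh vertex $v$. Add $v^-$ to $R$, with \emph{parent} $u$.
\item \emph{Slide.} Otherwise, add the last vertex $v$ of every gap to $R$, in any order, with parent $v^+$.
\end{itemize}
There are never more than $q$ gaps, so $|B(R)|\le2q$. The set of fresh vertices only shrinks. Since $G-B(R)$ is connected, there is a link from $R$ to a fresh vertex whenever a fresh vertex exists. Once none exists, two slides finish the process. Thus there are at most $N/q+2$ slides.

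\paragraph{The layers.}
Let $R_0=\emptyset$ and $R_1=\{y\}$. Let $R_{i+1}$ be the first value of $R$ strictly after $R_i$ at which no vertex of $R_i$ has a link to a fresh vertex. Put $L_i=R_i\setminus R_{i-1}$ and $B_i=B(R_i)$. By the choice of $u$ in a jump, a vertex of $L_{i+1}$ that is added in a jump has its parent in $L_i$.

Let $V_i$ consist of $L_i$ and the components of $G-V(P)$ whose earliest added neighbour is in $L_i$. If an edge joins $V_{\le i}$ to $v\in V_{>i}$, then $v$ lies on $P$ and has a link to $R_i$. Hence
\begin{equation}\label{eq:nbr}
\text{every neighbour of $V_{\le i}$ in $V_{>i}$ belongs to $L_{i+1}\cup B_{i+1}$.}
\end{equation}
If $i\ge2$ and there is a fresh vertex when $R=R_i$, then $L_i\cup B_i$ separates $G$, so $|L_i|\ge k/2$. There are therefore at most $2N/k+4$ layers.

\paragraph{The packing.}
If $z$ is on $P$, put $z'=z$. Otherwise let $z'$ be the earliest added neighbour of the component of $G-V(P)$ containing $z$. Let $y=u_0,u_1,\dots,u_t=z'$ be the sequence in which each vertex is the parent of the next. Define $f(u_{h-1})=u_h^+$ for $h\in[t]$, and $f(v)=v^+$ for the vertices of $P$ outside the sequence. Then $f$ is a bijection from $V(P)\setminus\{z'\}$ to $V(P)\setminus\{x\}$. It decomposes into a path from $x$ to $z'$, some cycles, and some fixed points. The fixed points are the vertices $u_{h-1}$ for which $u_h$ was added in a slide, so there are at most $N/q+2$ of them.

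Represent every other step of $f$ by an edge of $P$, or by the link of the corresponding jump. If such a link starts at $u$ and passes through a component of $G-V(P)$, then $u$ is the earliest added neighbour of that component. So these links use different components, and none uses the component containing $z$. Every cycle of $f$ includes a jump, from $u$ to $v$ say. As $v$ was fresh when $u$ was already in $R$, we have $f(v)\ne u$. We therefore obtain genuine cycles of $G$ and, after extending the path to $z$, a packing $\cF_0$.

Among the vertices $u_h$ in $L_i$, all but possibly the first were added in slides. So the set $U_i=L_i\setminus V(\cF_0)$ of fixed points in $L_i$ is empty or forms a subpath of $P$. Also, at most one of our links starts in $L_i$, and all of that link except its last vertex lies in $V_i$.

Consider the edges of $\cF_0$ from $V_{\le i}$ to $V_{>i}$. At most $2q$ are edges of $P$, and at most one is on a link starting in $L_i$. Any other is the last edge of a link from $R_{i-1}$ to a vertex $v\notin R_i$. Then $v^-\in R_i$, so $v\in B_i$, and $v$ determines the link. This gives at most $4q+1$ edges in total.

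\paragraph{Blocking paths that avoid the packing.}
For each odd $i$, consider the paths from $U_i$ to $U_{i+1}$ with interior in $V_i\setminus(L_i\cup V(\cF_0))$. If there are any, let $a_i$ and $a_i'$ be the first and last vertices of $U_i$ at which one starts. If $a_i\ne a_i'$, these two paths together with $U_i$ and $U_{i+1}$ contain a cycle through the whole subpath of $U_i$ from $a_i$ to $a_i'$. Add these cycles to $\cF_0$ to form $\cF$. The final layers are the sets $V_i\cup V_{i+1}$ with $i$ odd.

At most four pieces lie inside a final layer: the path, the new cycle, and two cycles of $\cF_0$. So at most $8q+6\le14q$ pieces meet it, and \ref{L1} holds. For \ref{L2}, take $X=B_i\cup B_{i+1}$, together with $a_i$ if it is defined. Suppose that a path from $V_{<i}$ to $V_{>i+1}$ avoids $X$ and the vertices of $\cF$ in $V_i\cup V_{i+1}$. It has a subpath from $V_{<i}$ to $V_{>i}$ with interior in $V_i$. By \eqref{eq:nbr}, the second vertex of this subpath is in $U_i$ and the last is in $U_{i+1}$. Its last vertex in $U_i$ lies between $a_i$ and $a_i'$, and so is in $X\cup V(\cF)$, a contradiction.
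\end{proof}

\subsection{Joining the pieces}
A splice deletes vertices and may destroy \ref{L2}. We therefore plan all the joins first, reserving many paths for each.

\begin{proof}[Proof of Lemma~\ref{lem:join}]
Put $D=4w$ and $\eta=\delta/(8D^2)$, and let $1/K\ll1/M\ll\eta$. We identify an interval of indices with the union of its layers.

\paragraph{The plan.}
We maintain a partition of $\cF$ into \emph{classes}, initially single pieces. If $V_a$ and $V_b$ are the first and last layers met by a class, its \emph{span} is $[a-1,b+1]$. By \ref{L1}, each index is initially in at most $D$ spans. We only merge classes whose spans intersect, so this remains true.

At stage $j$, if two or more classes remain, let $A_j$ be one with a shortest span. Every span that meets this span contains one of its two end indices, so there are at most $2D$ such spans. Take $K$ disjoint paths from $A_j$ to the other classes, with interiors avoiding $V(\cF)$. By \ref{L2}, applied to the two end indices, at most $2w$ of them leave the span of $A_j$. At least $(K-2w)/(2D)$ of the rest end in one class $B_j$, and at most $2w$ of these leave the span of $B_j$. So we can reserve $M$ disjoint paths from $A_j$ to $B_j$ within the intersection $W_j$ of the two spans. We call $W_j$ the \emph{window} of stage $j$, and merge $A_j$ with $B_j$. The plan has the following properties.
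\begin{enumerate}[label=\rm(P\arabic*)]
\item\label{P1} Every index is in at most $D$ windows.
\item\label{P2} At stage $j$, at most $2D$ classes have a vertex in $W_j$.
\item\label{P3} Each window $W_j$ meets at most $4D$ later windows.
\end{enumerate}
For \ref{P1}, note that a stage whose window contains $i$ reduces the number of spans containing $i$. We have already seen \ref{P2}. For \ref{P3}, at most $2D$ windows contain an end index of $W_j$, and a later stage whose window lies inside $W_j$ merges two classes with vertices in $W_j$.

\paragraph{Carrying out the plan.}
A vertex of $\cF$ is \emph{live} until it is first deleted. A current piece has \emph{absorbed} the original pieces from which it was spliced. In stage $j$ we splice the piece that has absorbed $A_j$ with other pieces, until it has absorbed $B_j$ too. The connectors will lie in $W_j$.

Call an earlier stage, and its connectors, \emph{foreign} to stage $j$ if its window meets $W_j$ but is not contained in it. There are at most $2D$ foreign stages, by \ref{P1}. Every subpath deleted in stage $j$ will lie in $W_j$ or in what remains of a foreign connector. (An edge that is deleted and later added again belongs to the connector that added it last.)

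\begin{claim}\label{cl:tracks}
Throughout stage $j$, at most $4D$ pieces meet $W_j$, so the stage has at most $4D$ splices. The vertices of the current pieces in $W_j$ can be covered by $O(D^4)$ disjoint subpaths of pieces, each of which lies in $W_j$, or lies in a foreign connector and has no live vertex.
\end{claim}

\begin{proof}
We use induction on $j$. A vertex of a current piece is live or lies on a connector from some stage $h$, in which case the piece has absorbed $A_h$. So a piece meeting $W_j$ has absorbed either a class with a vertex in $W_j$, or $A_h$ for a foreign stage $h$. By \ref{P2}, there are at most $4D$ such pieces.

There are thus $O(D^2)$ foreign connectors. A connector from stage $h$ loses edges only in stages whose windows meet $W_h$. By \ref{P3}, what remains of it consists of $O(D^2)$ subpaths, which we call \emph{fragments}. No interior vertex of a fragment is live.

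Cut the current pieces at the first and last edges of each foreign fragment, and at the original edges with exactly one end in $W_j$, of which there are at most $2w$. Also cut once each cycle that lies in $W_j$. Every resulting path is the interior of a foreign fragment, lies in $W_j$, or avoids $W_j$. Those that meet $W_j$ are as required.
\end{proof}

Let $T_h$ be the set of $2M$ ends of the paths reserved for stage $h$. In stage $j$, the \emph{protected} sets are $V(\cF)$ and the sets $T_h$ with $h\ge j$. At most $4D+2$ of them meet $W_j$. We will ensure that each splice of stage $j$ deletes at most $2\eta|T\cap W_j|$ live vertices from each protected set $T$. By \ref{P1}, a set $T$ then loses at most $4D\cdot2\eta\cdot D|T|=\delta|T|$ vertices while it is protected. For $T=V(\cF)$, this proves the lemma.

It remains to find the next splice in stage $j$, assuming that all earlier splices were as described and that $A_j$ and $B_j$ have been absorbed by different pieces. As $\delta\le1/4$, at least $M/2$ reserved paths have both ends live. Each has a subpath from the piece that has absorbed $A_j$ to another piece, with interior avoiding all current pieces.

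Give each live vertex of $W_j$ the weight $\sum_T1/|T\cap W_j|$, summing over the protected sets that contain it, and give all other vertices weight $0$. The total weight is at most $4D+2$. Divide the paths from Claim~\ref{cl:tracks} into segments, ending a segment as soon as its weight exceeds $\eta$. There are $O(D^4+D/\eta)$ segments, and the interior of each has weight at most $\eta$. Since $M$ is large, two of our $M/2$ subpaths join the same pair of segments. Splicing along them deletes weight at most $2\eta$, as needed.
\end{proof}

\section{Exact lengths}\label{sec:exact}

We turn to Theorem~\ref{thm:exact}. We find a small part of the cycle that can be rerouted to give a linear number of lengths, in steps of $2$. The rest of the cycle is then shortened in coarser steps.

\subsection{Lemmas}
Fix a cycle $C$ in $G$ and an integer $K$. A \emph{cell} $Z$ consists of one or two subpaths of $C$, called \emph{strands}, a vertex set $W(Z)$, and a set of \emph{arcs}. An arc is an edge of $G$ directed from a \emph{tail} to a \emph{head}, and no vertex is the tail of more than $K$ arcs. There are three types of cell.
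\begin{enumerate}[label=\rm(\arabic*)]
\item There is one strand $I$, we have $W(Z)=V(I)$, and all arcs lie within $V(I)$.
\item There is one strand $I$, and $W(Z)=V(I)\cup O$ with $O$ disjoint from $C$. All arcs go from $I$ to $O$, and no two tails are consecutive on $I$.
\item There are two disjoint strands $I,J$, we have $W(Z)=V(I)\cup V(J)$, and all arcs go from $I$ to $J$. The first vertex of $I$ and the last of $J$ are the \emph{outer ends}. The last vertex of $I$ and the first of $J$ are the \emph{inner ends}.
\end{enumerate}
The \emph{size} of $Z$ is the number of vertices on its strands. In the undirected graph formed by the strands and arcs, a \emph{rerouting} is a path between the ends of $I$ (types 1 and 2), or a pair of disjoint paths from the outer ends to the inner ends (type 3). Its \emph{saving} is the size of $Z$ minus the number of vertices it uses. Let $\Sigma(Z)$ be the set of savings. It contains $0$, and its elements are at most the size of $Z$ in absolute value.

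A \emph{system} is a collection of cells with disjoint vertex sets, such that either all have one strand, or all have type 3 and their strands appear on $C$ in the order $I_1,\dots,I_s,J_s,\dots,J_1$. Rerouting all the cells of a system, in any way, turns $C$ into another cycle. The \emph{savings} of the system are the elements of the sumset $\sum_Z\Sigma(Z)$. Finally, the \emph{value} of a cell is
\[\val(Z)=\max\{0,\ \#\text{arcs}-\#\text{tails}-100|W(Z)|\}.\]

\begin{lemma}\label{lem:interval}
For every $0<\rho<1$ there is $\sigma>0$ such that the following holds for all $K,N>0$. Suppose that a system has total size at most $N$ and total value at least $\rho KN$, and that each cell has size at most $\sigma N$. Then, for some even $a$, every even integer in $[a,a+\rho N/4]$ is a saving of the system.
\end{lemma}

\begin{lemma}\label{lem:coarse}
There is a constant $c$ such that the following holds. Let $I$ be a subpath of a cycle $C$ in an $n$-vertex graph. Let $Y$ be $V(I)$, or a set disjoint from $C$, or the vertex set of a subpath $J$ of $C$ disjoint from $I$. If at least $cn$ edges join $I$ to $Y$, then $C$ can be shortened by a positive even amount, by replacing $I$ (and $J$) by paths in $V(I)\cup Y$ with the same respective ends.
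\end{lemma}

\begin{proof}
If $Y$ is disjoint from $C$, some vertex of $Y$ has two neighbours whose distance along $I$ is divisible by $4$, and we take the shortcut through it. In the other cases, keep a quarter of the edges so that the positions of their first ends have one parity, as do the positions of their second ends. If $Y=V(I)$, two of these edges cross, because outerplanar graphs have fewer than $2n$ edges. We make the exchange along them.

If $Y=V(J)$, take edges $u_iv_i$ as in Theorem~\ref{thm:MT}, with $u_i$ on $I$ and $v_i$ on $J$. Replace the part of $I$ from $u_1$ to $u_4$ by the path that goes from $u_1$ to $v_1$, back along $J$ to $v_4$, and then to $u_4$. Replace the part of $J$ from $v_3$ to $v_2$ by the path that goes from $v_3$ to $u_3$, back along $I$ to $u_2$, and then to $v_2$. This omits four subpaths, each of odd order.
\end{proof}

\subsection{Proof of the exact length theorem}

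\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $1/d\ll1/K\ll1/t_3\ll1/t_2\ll1/t_1\ll\eps$, and note that $n>d$. Let $C$ be an $m$-cycle and let $\ell$ be as in the statement, so that $m\ge2\eps n$.

\begin{claim}\label{cl:system}
There are a cycle $C_1$, with $|C_1|\equiv m\pmod2$ and $|C_1|\ge m-2n/t_1$, a system on $C_1$, and a number $N\ge n/t_2$ with the following properties. The total size is at most $\min\{N,\eps n/5\}$, each cell has size at most $\sigma N$, and at least $\gamma N$ vertices are tails of exactly $K$ arcs. Here $(\gamma,\sigma)$ is one of
\[\Big(\frac\eps{36},\frac1{t_1}\Big),\qquad\Big(\frac1{2t_2^2},\frac1{t_3}\Big),\qquad\Big(\frac1{24t_1^3},\frac5{\sqrt{t_2}}\Big).\]
\end{claim}

\begin{proof}
Take a subpath $A$ of $C$ on $\lfloor\eps n/5\rfloor$ vertices, and call every second vertex of $A$ a \emph{source}. Divide $C$ into at most $2t_1$ subpaths of order at most $n/t_1$, so that $A$ is a union of some of them. Each source has at least $d/(3t_1)$ neighbours in its own subpath, or off $C$, or in one other subpath. One of these three alternatives holds for at least $\eps n/36$ sources.

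In the first case, give each of these sources $K$ arcs within its own subpath. The subpaths in $A$ are then cells of type 1, and we take $C_1=C$ and $N=n$.

We treat the second case under a weaker assumption:
\begin{itemize}
\item[$(*)$] some cycle $C_1$ of the required length has a subpath of order at most $\eps n/5$ containing at least $n/t_2^2$ pairwise non-consecutive vertices, each with at least $\sqrt d$ neighbours off $C_1$.
\end{itemize}
Divide this subpath into $t_3$ strands of order at most $n/t_3$, and assign the vertices off $C_1$ to strands independently and uniformly at random. In some outcome, at least half of the given vertices have $K$ neighbours assigned to their own strand. This gives cells of type 2, with $N=n$.

In the third case, put $d'=\lceil4\sqrt d\rceil$. There are distinct subpaths $I,J$, and a parity class of positions on $J$, such that at least $n/t_1^3$ sources on $I$ have $d'+2$ neighbours in this class. Fix $d'+2$ such arcs for each of these sources, and call all but the first and last \emph{inner}. Take disjoint subpaths $I_1<\dots<I_{t_2}$ of $I$, each containing $\mu=\lfloor n/(t_1^3t_2)\rfloor$ of these sources. Let $J_a=[l_a,r_a]$ be the shortest subpath of $J$ containing the heads of all inner arcs from $I_a$. An exchange along two arcs omits an even number of vertices, and at most $2n/t_1$.

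Suppose that some vertex $v$ lies in seven of the $J_a$. Reversing $C$ if necessary, there are four indices $a_1<a_2<a_3<a_4$ among them such that at least half of the inner arcs from $I_{a_i}$ end in $[l_{a_i},v]$. If $l_{a_1}\le l_{a_3}$, make an exchange along an arc from $I_{a_1}$ ending before $l_{a_1}$ and an arc from $I_{a_2}$ ending after $v$. The new cycle contains $I_{a_3}$ and avoids $[l_{a_3},v]$. So at least $\mu/4$ sources in $I_{a_3}$ have at least $d'/4$ neighbours off it, and $(*)$ holds. If $l_{a_3}<l_{a_1}$, the same argument with arcs from $I_{a_3}$ and $I_{a_4}$ gives $(*)$ for $I_{a_1}$.

Otherwise, since interval graphs are perfect, at least $t_2/6$ of the $J_a$ are pairwise disjoint. At least $t_2/12$ of these satisfy $|I_a|+|J_a|\le12n/t_2$. By the Erd\H{o}s--Szekeres theorem, $h+2$ of them appear on $J$ in monotone order, where $h=\lfloor\sqrt{t_2}/4\rfloor$. If the order is decreasing, the pairs $(I_a,J_a)$ are arranged as in a system. If it is increasing, an exchange along arcs from the first two pairs arranges the other $h$ pairs in this way. Keeping $K$ inner arcs at each source, we get $h$ cells of type 3, and we take $N=12hn/t_2$.
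\end{proof}

Let every vertex of $G$ \emph{select} $d$ of its neighbours, and put $r=\lceil8/\eps\rceil$. In each case of the claim we have $\sigma\ll\gamma/r$. So the system contains $r$ disjoint subsystems, each with at least $\gamma N/(2r)$ tails of $K$ arcs. Choose one whose vertex set $W$ is selected at most $dn/r$ times in total. Its value is at least $(K-1)\gamma N/(2r)-100n\ge\gamma KN/(4r)$. By Lemma~\ref{lem:interval}, its savings include all even integers in $[a,a+n/t_3]$, for some even $a$ with $|a|\le\eps n/5$.

Consider the cycles that contain the strands of this subsystem in the same cyclic order and direction as $C_1$, contain no other vertex of $W$, and have length at least $\ell+a$ and of the same parity as $m$. The cycle $C_1$ is one of them. Let $C_2$ be a shortest one.

At least $\eps n/2$ vertices of $C_2$ lie outside $W$, so their selections give at least $\eps dn/8$ edges avoiding $W$. There are at most $t_3$ strands, so $C_2-W$ can be divided into at most $5t_3$ subpaths of order at most $n/(2t_3)$. As $d$ is large, Lemma~\ref{lem:coarse} applies to one of these subpaths, with $Y$ being one of the subpaths or the set of vertices outside $V(C_2)\cup W$. It shortens $C_2$ by an even amount of at most $n/t_3$, and preserves the arrangement of the strands. By minimality, $|C_2|<\ell+a+n/t_3$. Thus $|C_2|-\ell$ is a saving of the subsystem, and rerouting gives a cycle of length $\ell$.
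\end{proof}

\subsection{Rerouting one cell}
We will show that a cell either has many savings or can be halved with little loss of value. For this we need the following lemma, proved in Section~\ref{sec:count}.

\begin{lemma}\label{lem:count}
Let $A,B$ be disjoint paths, let $S\subseteq V(A)$ and let $\lambda\in\{1,2\}$. Suppose that every vertex of $S$ is joined to $B$ by a path of length $\lambda$, its \emph{rung}, whose interior avoids $A\cup B$. Suppose also that rungs with different ends on $B$ are disjoint. Then the union of $A$, $B$ and the rungs contains paths of at least $10^{-14}|S|$ different lengths from any given end of $A$ to any given end of $B$.
\end{lemma}

\begin{lemma}\label{lem:cell}
There is an absolute constant $0<c_1<1$ such that every cell $Z$ of positive value has the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Some saving is at least $\val(Z)/K$.
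\item There is a set of savings whose differences have greatest common divisor $2$.
\item In any system, $Z$ can be replaced by at most two cells, each of at most $2/3$ of its size, so that the total value drops by at most $K(|\Sigma(Z)|-1)/c_1$. This does not increase the total size or create new savings.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=W(Z)$ and $\Sigma=\Sigma(Z)$.

(i) Take a rerouting with as few vertices as possible. In the graph of the cell its paths are induced, and any other vertex has at most three neighbours on each path. If there are two paths, number their vertices from the outer ends. There are no edges $(i,j)$ and $(i',j')$ between them with $i+2\le i'$ and $j>j'$, as these would give a smaller rerouting. So at most $|W|$ edges join the paths for each parity of $i$. In total, at most $9|W|$ edges, and hence at most $18|W|$ arcs, meet the rerouting. It therefore omits some number $\tau\ge\val(Z)/K$ of tails.

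This proves (i) for types 1 and 3. For type 2, suppose that the rerouting uses $o$ vertices of $O$. Then it omits $\tau+o$ of the subpaths of $I$ between consecutive tails. Each of these has an interior vertex, so the saving is again at least $\tau$.

(ii) It suffices to find a rerouting that contains a subpath of $I$ and avoids a vertex $v$ with five neighbours on that subpath. Indeed, three of the neighbours have positions $p_1<p_2<p_3$ of the same parity. The three shortcuts through $v$ change the saving by $p_2-p_1-2$, $p_3-p_2-2$ and $p_3-p_1-2$, and these numbers have greatest common divisor $2$.

For type 2, take $I$ itself and a vertex of $O$ with five neighbours on it. For the other types, write the edges given by arcs as pairs $(u,v)$, with $u<v$ for type 1 and with $u$ on $I$ for type 3. There are more than $50|W|$ pairs. For each $u$, discard the pairs with the first and last $v$. Some $v$ is still paired with seven vertices $u_1<\dots<u_7$. For type 1, use the edge from $u_7$ to a vertex after $v$ as a shortcut. For type 3, make the exchange along an edge from $u_6$ to a vertex before $v$ and an edge from $u_7$ to a vertex after $v$.

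(iii) First delete the arcs at tails with only one arc, which does not change the value. The size $s$ of $Z$ is at least $2$, so $\lceil s/2\rceil\le2s/3$. Also $|\Sigma|\ge2$, by (ii). It is thus enough to divide $Z$ into cells of size at most $\lceil s/2\rceil$ while losing $O(K|\Sigma|)$ arcs. In each case below, reroutings of the new cells combine into a rerouting of $Z$.

For types 1 and 2, cut $I$ into halves $A$ and $B$. For type 2, give $B$ the vertices of $O$ that receive an arc from $B$, and give $A$ the rest. Every tail of a lost arc has a rung to the other half: an edge for type 1, and a path through $O$ for type 2, where we fix one neighbour in $B$ for each relevant vertex of $O$. By Lemma~\ref{lem:count}, there are $O(|\Sigma|)$ such tails.

For type 3, we first show that each vertex $v$ of $J$ receives at most $2|\Sigma|+2$ arcs. Consider the tails that have an arc to $v$ and an arc to a later vertex. Let $u^*$ be the last of them, with an arc to $v^*>v$. For the other such tails $u$, the exchanges along $uv$ and $u^*v^*$ have distinct savings. The tails with an arc to $v$ and an arc to an earlier vertex are handled symmetrically.

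Now consider all ways of cutting $I$ into $I_1<I_2$ and $J$ into $J_1<J_2$, with empty parts allowed, so that $|I_1|+|J_2|=\lfloor s/2\rfloor$. The new cells will be $(I_1,J_2)$ and $(I_2,J_1)$, where a cell with an empty strand is discarded. We lose $e_1+e_2$ arcs, where $e_i$ counts the arcs from $I_i$ to $J_i$. Order the cuts by $|I_1|$. The first has $e_1=0$ and the last has $e_2=0$. Between consecutive cuts, $e_2$ drops by at most $K+2|\Sigma|+2$.

If the first cut has $e_2=0$, we use it. Otherwise we use the last cut with $e_2>0$, for which $e_2\le K+2|\Sigma|+2$. An arc from $I_2$ to $J_2$ gives a path in $I_2\cup J_2$ between the last vertices of $I$ and $J$. Any path in $I_1\cup J_1$ between the first vertices of $I$ and $J$ completes it to a rerouting. So $e_1=O(K|\Sigma|)$, by Lemma~\ref{lem:count}.
\end{proof}

\subsection{Finding an interval of savings}
We halve the cells repeatedly. At some step $j$ a proportion of about $1/j^2$ of the value is lost. The number of cells with many savings is then exponential in $j$, which is enough for Lev's theorem.

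\begin{proof}[Proof of Lemma~\ref{lem:interval}]
In each step, discard the cells of value $0$ and apply Lemma~\ref{lem:cell}(iii) to the others. Eventually no cell is left. So there is a first step $j\ge1$ in which the total value drops by more than $\rho KN/(4j^2)$. Consider the cells of positive value just before this step. Their total value is at least $\rho KN/2$, each has size at most $s=\sigma N(2/3)^{j-1}$, and
\[\sum_Z(|\Sigma(Z)|-1)\ge\beta N,\qquad\text{where }\beta=\frac{c_1\rho}{4j^2}.\]
Put $g=\lceil500/\beta\rceil$. Since $N/s=(3/2)^{j-1}/\sigma$, we can choose $\sigma$ in terms of $\rho$ alone so that $4g\le\beta N/(8s)$ and $8gs\le\rho N/8$, whatever $j$ is.

Partition the cells into at most $2N/s$ \emph{bundles}, each of total size at most $2s$. The contribution of a bundle to the sum above is less than its number of savings, and so is at most $4s$. Hence at least $\beta N/(8s)$ bundles have at least $\beta s/4$ savings each. Take $g$ disjoint groups of four such bundles.

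Any two of these bundles together have at least $\beta s/8$ even savings. Indeed, either one of them already does, or we can add a fixed odd saving of one to the odd savings of the other. In the same way, Lemma~\ref{lem:cell}(ii) shows that the differences of their even savings have greatest common divisor $2$. So, for each group, the halves of its even savings form a subset of $[-4s,4s]$ with at least $h=\max\{3,\lceil\beta s/8\rceil\}$ elements, which lies in no progression with difference greater than $1$. As $h-2\ge\beta s/24$, Theorem~\ref{thm:lev} applies to translates of these sets. Thus the savings of the $g$ groups include all even integers in an interval with even ends and length at least $4s$.

The remaining cells have total value at least $\rho KN/2-8gsK\ge3\rho KN/8$. By Lemma~\ref{lem:cell}(i), they have positive savings, each at most $s$, with sum at least $3\rho N/8$. Pair up the odd ones, discarding at most one. This gives even savings of at most $2s$, from disjoint sets of cells. Including them one at a time extends our interval to length at least $3\rho N/8$.
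\end{proof}

\section{Counting path lengths}\label{sec:count}

It remains to prove Lemma~\ref{lem:count}. Direct $A$ and $B$ so that the given ends are the first vertex of $A$ and the last vertex of $B$. Represent each rung by the point $(a,b)$ given by the positions of its ends. The values $a$ are distinct, and we call a set of points with the same $b$ a \emph{level}. Keeping at least $|S|/64$ points, we may assume that all values $a$ are congruent modulo $8$, as are all values $b$.

The idea is that detours through $B$ can realise both $b-a$ and $b+a$, up to signs and translations. These two quantities determine $a$, so Ruzsa's inequalities force many lengths.

\subsection{Fans}
Two sets of points are \emph{separated} if their $a$-coordinates span disjoint intervals, and so do their $b$-coordinates. Points $(a,b)$ and $(a',b')$ with $a<a'$ are \emph{rising} if $b\le b'$, and \emph{falling} if $b\ge b'$. A \emph{rising fan} consists of a point, its \emph{apex}, and a possibly empty set of points that are rising with the apex and are all to its left or all to its right. \emph{Falling fans} are defined in the same way.

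\begin{claim}\label{cl:fans}
Any $m$ points contain rising fans of total size at least $m/8$, each strictly to the left of and strictly above the next. The same holds for falling fans, with `below' in place of `above'.
\end{claim}

\begin{proof}
By symmetry it suffices to treat rising fans, and we use induction. Rank the points by $a$, and also by $b$ with ties broken by $a$. Let $F$ be a largest rising fan, with $D+1$ points. For a point with ranks $(i,j)$, the number of points with both ranks larger, minus the number with both ranks smaller, is $m+1-i-j$. So $|m+1-i-j|\le D$, and the $a$-ranks of any rising pair differ by at most $2D$. Remove the points whose $a$-rank is within $4D$ of that of the apex of $F$; there are at most $8|F|$ of them. The remaining points on the left lie strictly above $F$, and those on the right lie strictly below it. Apply induction to both sides.
\end{proof}

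\subsection{Detours}
For a non-empty set $X$ of points, let $A_X$ and $B_X$ be the subpaths spanned by its coordinates. Consider the paths with the same ends as $A_X$ in the union of $A_X$, $B_X$ and the rungs of $X$. Let $\Delta(X)$ be the set of their lengths minus the length of $A_X$. If $X_1,\dots,X_t\subseteq X$ are pairwise separated, then $\Delta(X)\supseteq\Delta(X_1)+\dots+\Delta(X_t)$.

Two points of $X$ on different levels give a detour through $B$, so
\begin{equation}\label{eq:detour}
|b-b'|-|a-a'|+2\lambda\in\Delta(X).
\end{equation}
Two points on the same level give $2-|a-a'|$ or $4-|a-a'|$. None of these numbers is divisible by $8$, whereas $0\in\Delta(X)$. Hence $|\Delta(X)|\ge2$ if $|X|\ge2$, and $|\Delta(X)|$ is at least the size of any level in $X$.

\begin{claim}\label{cl:detours}
We have $|\Delta(X)|\ge c|X|$, where $c=10^{-10}$.
\end{claim}

\begin{proof}
We use induction on $m=|X|$. We may assume that $m>1/c$ and that every level has fewer than $m/8$ points. Some horizontal line then has at least $3m/8$ points strictly on each side. The left half of one side and the right half of the other are separated, for a suitable choice of sides. So there are separated sets $X',Y_0\subseteq X$ of size $\lceil m/6\rceil$.

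A \emph{block} is a set $Y$ with two points $p\ne q$ such that $Y\setminus\{q\}$ is a rising fan with apex $p$, and $Y\setminus\{p\}$ is a falling fan with apex $q$. We find pairwise separated blocks in $X'$ of total size at least $|X'|/512$. Apply Claim~\ref{cl:fans} to get rising fans in $X'$. If at least $|X'|/16$ of them are single points, pair these up consecutively, noting that any two points form a block.

Otherwise the fans have at least $|X'|/32$ non-apex points. Consider one fan, with apex $p$ on the left, say. Apply Claim~\ref{cl:fans} to its other points to get falling fans $H_1,H_2,\dots$, from left to right, and put $H_0=\{p\}$. For $i\ge1$, the set $H_i$ together with a point of $H_{i-1}$ is a block. The blocks with $i$ odd are pairwise separated, as are those with $i$ even. Choosing the better parity in each fan gives the desired total.

List the blocks as $Y_1,Y_2,\dots$ in decreasing order of size. Fix an odd $i$, let $p,q$ be the two apexes of $Y_i$, and put $U=\Delta(Y_{i-1})$. By induction, $|U|\ge c|Y_i|$. We show that
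\begin{equation}\label{eq:gain}
|U+\Delta(Y_i)|\ge\sqrt c\,|Y_i|/2.
\end{equation}
If at least half of $Y_i$ lies on the levels of $p$ and $q$, then $|\Delta(Y_i)|\ge|Y_i|/4$, which suffices. Otherwise, let $T_-$ and $T_+$ be the sets of values $b-a$ and $b+a$ over the points of $Y_i$ on other levels. Then $T_+-T_-$ contains $2a$ for each such point, so it has at least $|Y_i|/2$ elements. By \eqref{eq:detour}, applied with $p$ and with $q$, the set $\Delta(Y_i)$ contains a translate of $T_-$ or $-T_-$, and a translate of $T_+$ or $-T_+$. Theorem~\ref{thm:ruzsa} gives $|U+\Delta(Y_i)|^2\ge|U||T_+-T_-|$, and \eqref{eq:gain} follows.

The left side of \eqref{eq:gain} is at least $2$, so subtracting $1$ at most halves it. The blocks with odd index have at least half of the total size, which is at least $m/3072$. Therefore
\[|\Delta(X)|\ge\sum_{i\text{ odd}}\frac{\sqrt c}4\,|Y_i|\ge\frac{\sqrt c\,m}{24576}\ge cm.\qedhere\]
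\end{proof}

\subsection{Proof of the counting lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Take rising fans as in Claim~\ref{cl:fans}, of total size at least $|S|/512$. Let $F$ be one of them, with $A_F=[a_-,a_+]$ and $B_F=[b_-,b_+]$. Consider the paths that follow $A$ from its start to $a_-$, go to $b_+$ using only $A_F$, $B_F$ and the rungs of $F$, and follow $B$ to its end.

If such a path meets $A_F$ in $t$ maximal subpaths, then it omits at least $7(t-1)$ vertices of $A_F$ and has at most $2t-1$ vertices outside $A\cup B$. Its order is therefore between $|B|+a_--b_++1$ and $|B|+a_+-b_-+2$. These ranges are disjoint for different fans. So it suffices to find $c|F|/10$ lengths for each $F$.

If some level contains at least $|F|/10$ points of $F$, the paths that use just one of their rungs have distinct lengths. Assume that there is no such level. We find a set $X\subseteq F$ of at least $|F|/5$ points, and a path as above that contains $A_X$ and avoids $B_X$ and the interiors of the rungs of $X$. Claim~\ref{cl:detours} then finishes the proof.

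Let $r$ be the apex of $F$, and let $F'$ be the set of points of $F$ not on its level. If $r$ is on the right, take $X=F'$ and the path that uses only the rung $r$. Otherwise, let $p$ be a highest point of $F'$ and let $q$ be the rightmost. At least $7|F|/10$ points of $F'$ are on neither of their levels. Each of these is to the left of $p$, or below $q$, or both to the right of $p$ and above $q$. Let $X$ be the largest of these three sets.

In the first two cases, use only the rung $p$ or only the rung $q$, respectively. In the third case we have $a_r<a_p<a_q$ and $b_r<b_q<b_p$. Cross the rung $r$, follow $B$ forwards to the rung $q$ and cross it, follow $A$ backwards to the rung $p$ and cross it, and continue along $B$. This path has the required properties.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that constant connectivity, a Hamilton path and a triangle force almost all cycle lengths. For fixed $k$, both ends of the range in Theorem~\ref{thm:main} must exclude linearly many lengths. For the upper end, join $k$ vertices completely to $k+1$ disjoint large cliques of equal order. This graph has a Hamilton path, but every cycle misses a clique.

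For the lower end, let $k\ge3$ and fix a $k$-regular, $k$-connected Hamiltonian graph $H$ of girth at least $4k^2$; random regular graphs provide examples (see \cite{Wormald}). Replace each vertex by the $k$th power of a path on $s$ vertices, with $s$ large, and attach its $k$ edges at positions $\lfloor s/k\rfloor$ apart. The resulting graph is $k$-connected and has triangles. It is Hamiltonian, because these powers of paths are Hamilton-connected. A cycle that leaves one copy makes at least $4k^2$ passages through copies, each of length at least $s/(2k^2)$. So no cycle has length strictly between $s$ and $2s$, where $s=n/|H|$.

Our results are asymptotic. They do not imply the exact results of \cite{Letzter,LYZ1}, and they leave the Jackson--Ordaz conjecture open for small graphs. We used the short odd cycle in Theorem~\ref{thm:main} only to obtain long cycles of both parities, and we do not know whether a bound on its length is needed.

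\begin{question}
Is there, for every $\eps>0$, a $k$ such that every non-bipartite $k$-connected graph with a path on $N$ vertices has both an odd and an even cycle of length at least $(1-\eps)N$?
\end{question}

\end{document}
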